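\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\UU}{\mathcal U}
\newcommand{\MM}{\mathbf M}
\newcommand{\BS}{\mathsf{BS}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wind}{wind}

\begin{document}
\title{Matricial stability of surface groups and Baumslag--Solitar groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Unitary matrices which satisfy the relation of a closed hyperbolic surface group up to $\delta$ in operator norm are within $C\sqrt\delta$ of an exact solution of the same size, provided, in the orientable case, that their winding number vanishes. The constant is universal and the exponent is optimal. In particular, all non-orientable surface groups are matricially stable. The same method shows that all surface groups are Hilbert--Schmidt stable. We also determine the stability properties of every Baumslag--Solitar group, and show that a group with a matricially stable subgroup of finite index need not be matricially stable. This answers two questions of Eilers, Shulman and S\o rensen and one of Willett.
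\end{abstract}

\tableofcontents

\section{Introduction}

A system of equations is stable if its approximate solutions lie near exact ones. For unitary matrices of a fixed size this follows from compactness, so the problem is to obtain estimates which do not depend on the size.

The model case is the equation $uv=vu$ in the operator norm. Voiculescu \cite{Voi} showed that it is unstable, and his example is detected by a winding number \cite{Kaz,EL}. Gong and Lin \cite{GL} and Eilers, Loring and Pedersen \cite{ELP2} proved that there is no other obstruction. The relation of the Klein bottle group has no winding number, and it is stable \cite{ELP1}.

For general groups this property, called matricial stability, was studied by Eilers, Shulman and S\o rensen \cite{ESS}. They proved that finitely generated virtually free groups have it, and that a wallpaper group has it exactly when it contains an orientation-reversing element. They showed that it fails for orientable surface groups and for the Baumslag--Solitar groups $\BS(m,m)$ and $\BS(2,3)$. They asked which Baumslag--Solitar groups are stable, singling out $\BS(1,k)$, and whether stability passes from a subgroup of finite index to the whole group.

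Since then, Dadarlat \cite{Dad} has shown that even rational cohomology obstructs matricial stability for a large class of groups. Positive results have been scarcer. Matricial stability is preserved by amalgams and HNN extensions over finite groups \cite{GS}, but most other results allow the dimension to grow. The closest to ours is due to Willett \cite{Wil}: an almost representation of a surface group, with vanishing winding number in the orientable case, can be corrected after adding a representation of uncontrolled dimension. He asked whether this summand can be omitted \cite[Section 1.3]{Wil}. Other corrections in a larger dimension are obtained in \cite{FFW} and, for $\ZZ^2$ with a negligible enlargement, in \cite{LS}.

We show that no summand is needed. For a closed hyperbolic surface, a defect $\delta$ with no winding obstruction can be removed by moving the generators by at most $C\sqrt\delta$ (Theorem \ref{surface}). The constant depends on neither the dimension nor the genus, and the exponent cannot be improved.

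It is then natural to expect the dichotomy for wallpaper groups to hold for all crystallographic groups of the hyperbolic plane. We prove it when the quotient surface has at least two handles or three crosscaps (Theorem \ref{NEC}), and we disprove it for two crosscaps (Theorem \ref{index}). The counterexample contains a non-orientable surface group with finite index, so it settles the finite index question for matricial stability.

We answer the question on Baumslag--Solitar groups completely (Theorem \ref{BS}). The group $\BS(m,n)$ is matricially stable if and only if $m\ne n$ and $\min(|m|,|n|)=1$, and it is never weakly $C^*$-stable. The positive part rests on the matricial stability of lamplighter groups (Theorem \ref{lamp}). For the Hilbert--Schmidt stability of these amenable groups see \cite{LV,DV}.

Our argument for surfaces is variational. We minimize a smoothed norm of the defect plus a penalty for moving the generators. If a substantial defect remained, negative Euler characteristic would produce a direction of negative second derivative. This is modelled on Atiyah and Bott's computation of the Morse index of the Yang--Mills functional \cite{AB}. The work lies in making it uniform in the rank, at points which are only approximately critical.

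In Section \ref{secHS} we apply the same argument to the normalized Hilbert--Schmidt norm and prove that all surface groups are Hilbert--Schmidt stable. For hyperbolic surfaces the previous result allowed an arbitrary increase of dimension \cite{FFW}.

\section{Preliminaries}

\subsection{Stability for groups}

We write $\|\cdot\|$ for the operator norm, $\Tr$ and $\tr$ for the usual and the normalized trace, $\|Y\|_q=(\Tr|Y|^q)^{1/q}$ for $q>0$, and $\|Y\|_{\HS}=\tr(Y^*Y)^{1/2}$. As in \cite{ESS}, $\{x,y\}=xyx^{-1}y^{-1}$ and $[x,y]=xy-yx$.

An \emph{approximate representation} of a countable group $G$ in unital $C^*$-algebras $B_n$ is a sequence of maps $\varphi_n\colon G\to\UU(B_n)$ with $\|\varphi_n(gh)-\varphi_n(g)\varphi_n(h)\|\to0$ for all $g,h$. The group is \emph{weakly $C^*$-stable} if for each such sequence there are homomorphisms $\pi_n\colon G\to\UU(B_n)$ with $\|\varphi_n(g)-\pi_n(g)\|\to0$ for all $g$. It is \emph{matricially stable} if this holds whenever the $B_n$ are matrix algebras. Using $\|\cdot\|_{\HS}$ in the latter definition gives \emph{Hilbert--Schmidt stability}. These properties can be tested on generators and relations. The group is \emph{$C^*$-stable} if $C^*(G)$ is semiprojective, which implies weak $C^*$-stability.

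\begin{theorem}[\cite{ESS}]\label{vf}
Every finitely generated virtually free group, equivalently every fundamental group of a finite graph of finite groups, is $C^*$-stable.
\end{theorem}

If $R\in\UU(n)$ satisfies $\det R=1$ and $\|R-1\|<2$, put
\[
\wind R=\frac1{2\pi i}\Tr\log R\in\ZZ .
\]
This integer is locally constant and additive under direct sums. The Voiculescu matrices are $\Omega_n=\diag(e^{2\pi ij/n})_{j=1}^n$ and the cyclic shift $S_n$. They satisfy $\{\Omega_n,S_n\}=e^{2\pi i/n}1$, which has winding number $1$ for $n\ge3$.

\subsection{Two facts about matrix norms}

The Birman--Koplienko--Solomyak inequality \cite{Ando} states that $\|A^{1/2}-B^{1/2}\|_q\le\|A-B\|_{q/2}^{1/2}$ for positive matrices $A,B$ and $q\ge1$. Hence, for $W$ unitary and $\Delta$ self-adjoint,
\begin{equation}\label{ando}
\|[W,|\Delta|]\|_q\le\|[W,\Delta^2]\|_{q/2}^{1/2}.
\end{equation}
We also use the standard Gaussian smoothing of a norm. Give $\MM_n$ the real inner product $\Re\Tr(X^*Y)$.

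\begin{lemma}\label{smooth}
For $\sigma>0$ there is a smooth convex function $\Phi_\sigma$ on $\MM_n$ which is $1$-Lipschitz for the operator norm, satisfies $\|Y\|\le\Phi_\sigma(Y)\le\|Y\|+\sigma$, and has Hessian of trace at most $16n/\sigma$.
\end{lemma}
\begin{proof}
Let $Z$ be a standard Gaussian vector in $\MM_n$. Its real and imaginary parts each have expected norm at most $2\sqrt n$, so $m=\mathbb E\|Z\|\le4\sqrt n$. Put $s=\sigma/m$ and $\Phi_\sigma(Y)=\mathbb E\|Y+sZ\|$. Only the last assertion needs proof. By Gaussian integration by parts, the Laplacian of $\Phi_\sigma$ at $Y$ is $s^{-1}$ times the expected derivative of the norm at $Y+sZ$ in the direction $Z$. This is at most $m/s=m^2/\sigma$.
\end{proof}

\section{Stability criteria}

\subsection{An open mapping theorem}

Let $d\in\{3,4\}$ and let $w$ be the word
\[
w=\{x_1,x_2\}\{x_3,x_4\}\quad(d=4),\qquad w=\{x_1,x_2\}x_3^2\quad(d=3).
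\]

\begin{theorem}\label{open}
There is a universal constant $C$ with the following property. Let $U\in\UU(n)^d$, $T\in\UU(n)$ and $\delta=\|w(U)-T\|$. If $d=4$, assume that $\delta<2$, $\det T=1$ and $\wind(w(U)T^*)=0$. Then there is $V\in\UU(n)^d$ with
\[
w(V)=T,\qquad\max_j\|V_j-U_j\|\le C\sqrt\delta .
\]
\end{theorem}

The case $d=3$ applies equally to the word $x^2y^2z^2$. Indeed,
\begin{equation}\label{dyck}
x^2y^2z^2=\{c(yz)^{-1}c^{-1},\,cxyc^{-1}\}\,c^2,\qquad c=xyz,
\end{equation}
and this substitution is an automorphism of the free group. It and its inverse act on $\UU(n)^3$ with Lipschitz constants independent of $n$.

We first compute two derivatives of $w$. Put $s_j=1$, except that $s_3=-1$ when $d=3$. Given unitaries $A_1,\dots,A_d$ in a $C^*$-algebra, let $\pi_j$ be the $j$th coordinate row of length $d$, and let $\xi_1,\dots,\xi_{2d}$ be the rows
\begin{align*}
&\pi_1,\ \pi_2,\ -A_1\pi_1,\ -A_2\pi_2,\quad \pi_3,\ \pi_4,\ -A_3\pi_3,\ -A_4\pi_4&&(d=4),\\
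&\pi_1,\ \pi_2,\ -A_1\pi_1,\ -A_2\pi_2,\quad \pi_3,\ -A_3\pi_3&&(d=3).
\end{align*}
For a self-adjoint element $\Delta$ define a row and a self-adjoint $d\times d$ matrix by
\begin{equation}\label{DQ}
D=\sum_k\xi_k=(1-A_1,\dots,1-A_d),\qquad
Q(\Delta)=i\sum_{k<l}(\xi_k^*\Delta\xi_l-\xi_l^*\Delta\xi_k).
\end{equation}
In the next lemma these operators act on $\MM_n$, with inner product $\Tr(X^*Y)$.

\begin{lemma}\label{deriv}
For $V\in\UU(n)^d$ there are $f_j,g_j\in\UU(n)$ such that the following holds with $A_j=s_j\Ad g_j$. Let $\varphi$ be a smooth real function near $1\in\MM_n$, with Hessian $\varphi''$ and differential $Y\mapsto\Re\Tr((K+iH)Y)$ at $1$, where $K,H$ are self-adjoint. Put $\Delta=\frac12\ad H$. For a $d$-tuple $X$ of self-adjoint matrices let $V_j(t)=\exp(itf_j^*X_jf_j)V_j$. Then the first and second derivatives of $\varphi(w(V(t))w(V)^*)$ at $0$ are
\[
-\Tr(H\,DX)\quad\text{and}\quad
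\varphi''(iDX,iDX)-\Tr(K(DX)^2)+\langle X,Q(\Delta)X\rangle .
\]
Moreover, with $H_0=H-\tr(H)1$ and $q\ge1$,
\begin{equation}\label{compare}
\|A_j\Delta-s_j\Delta A_j\|_q\le n^{1/q}\|H-A_j^*H\|_q,\qquad
\|\Delta\|_q\ge\tfrac12n^{1/q}\|H_0\|_q .
\end{equation}
\end{lemma}
\begin{proof}
Substitute $e^{itZ_j}V_j$ for $x_j$ and move the exponentials to the left. An occurrence of $x_j^{\pm1}$ contributes $\exp(\pm it\,uZ_ju^*)$, with $u$ depending only on $V$. Call this unitary $f_j$ at the first occurrence and $g_jf_j$ at the second. With $Y_k=\xi_kX$ we get
\[
w(V(t))w(V)^*=\prod_ke^{itY_k}
=1+itDX-\frac{t^2}2\Big((DX)^2+\sum_{k<l}[Y_k,Y_l]\Big)+O(t^3).
\]
The formulas follow, since $\langle X,Q(\Delta)X\rangle=-i\sum_{k<l}\Tr(H[Y_k,Y_l])$.

The first inequality holds because $A_j\Delta A_j^*-s_j\Delta=\frac{s_j}2\ad(A_jH-H)$. The second is Jensen's inequality, as the eigenvalues of $2\Delta$ are the differences of those of $H$.
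\end{proof}

\subsection{A signature inequality}

The kernel of $D$ has dimension at least $d-1$. We show that $Q$ is nonnegative on at most $d/2$ of these dimensions. This is a tracial form of the classical bound on the signature of a flat unitary bundle over a surface with boundary (see \cite{KPW}), and we prove it by spectral averaging.

\begin{lemma}\label{signature}
Let $\mathcal N$ be a von Neumann algebra with a faithful normal tracial state $\tau$, extended to matrices by summing over the diagonal. Let $\gamma=\gamma^*$ and $A_1,\dots,A_d$ be unitaries in $\mathcal N$ with $A_j\gamma=s_j\gamma A_j$. If a projection $e\in\MM_d(\mathcal N)$ satisfies $De=0$ and $eQ(\gamma)e\ge0$, then $\tau(e)\le d/2$.
\end{lemma}
\begin{proof}
The word $w$ has two blocks, each a commutator in $m=2$ variables or a square in $m=1$ variable. Let $D_0,Q_0$ be given by \eqref{DQ} for a single block, with $\Delta=\gamma$. Put $B_0=D_0^*D_0$ and
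\[
G=B_0-iQ_0=2+\sum_{k<l}\big(\xi_k^*(1+\gamma)\xi_l+\xi_l^*(1-\gamma)\xi_k\big).
\]
We claim that $G$ is invertible and $\Im\tau(\log G)=0$. Here the principal logarithm makes sense because $\Re G\ge0$.

For a square, $G=2(1-Y)$ with $Y=\frac12(1+\gamma)(A_3+A_3^*)$. Since $Y^2=0$ and $\gamma Y\gamma=-Y$, we have $\log G=\log2-Y$ and $\tau(Y)=0$.

For a commutator, with unitaries $A,B$, we have $G=(1+\gamma)M+(1-\gamma)M^*$, where
\begin{align*}
M&=\begin{pmatrix}1-A&1-B+A^*B\\-A&1-B\end{pmatrix}\\
&=\begin{pmatrix}1&1-A^*\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\(1-B)A&1\end{pmatrix}
\begin{pmatrix}0&A^*\\-A&0\end{pmatrix}.
\end{align*}
Thus $M$ is invertible, and $\Re M=B_0/2\ge0$. Deform $A$ and $B$ smoothly to $1$ through unitaries commuting with $\gamma$. For $p=\frac12(1\pm\gamma)$, the derivative of $\tau(p\log M)$ is $\tau(pM^{-1}\dot M)$, and each of the three factors contributes zero to it. At $A=B=1$ the matrix $M$ has scalar entries and eigenvalues $\pm i$. Hence $\tau(p\log M)=0$, which proves the claim.

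Write $\nu(Y)$ for the trace of the spectral projection of $Y$ for $(-\infty,0)$, and let $d\mu=dt/(\pi(1+t^2))$. For $\rho>0$ the function
\[
u_\rho(z)=\Im\tau\log\big(\rho^2-i(Q_0+zB_0+\rho)\big)
\]
is harmonic on the upper half-plane and continuous up to the real line. The argument of the logarithm has positive real part, so $|u_\rho|\le m\pi/2$ by von Neumann's inequality. Therefore $u_\rho(i)=\int u_\rho\,d\mu$. As $\rho\to0$ we have $u_\rho(i)\to0$ by the claim, and $u_\rho(t)\to\pi\nu(Q_0+tB_0)-m\pi/2$ for real $t$. So
\begin{equation}\label{average}
\int\nu(Q_0+tB_0)\,d\mu(t)=m/2 .
\end{equation}

Now label the blocks by $1$ and $2$, and let $Q^t=(Q_1+tB_1)\oplus(Q_2-tB_2)$. Since $(D_1,0)e=-(0,D_2)e$, compression by $e$ kills both the terms of $Q(\gamma)$ which mix the blocks and $B_1\oplus(-B_2)$. Thus $eQ^te=eQ(\gamma)e\ge0$. The negative spectral projection of $Q^t$ therefore meets $e$ trivially, and $\nu(Q^t)\le d-\tau(e)$. Integrating and using \eqref{average} gives $d/2\le d-\tau(e)$.
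\end{proof}

We need an approximate version, with the same scale $\eta$ in two of its hypotheses. This is what gives the optimal exponent.

\begin{proposition}\label{key}
There is $\epsilon>0$ with the following property. Let $q\in\{1,2\}$ and $0<\eta\le\epsilon$. Let $A_j$ be unitaries on a finite-dimensional Hilbert space $E$, and let $\Delta\ne0$ and $\Theta_0$ on $E$, and $\Theta_1$ on $E^d$, be self-adjoint. Suppose that the three numbers
\begin{equation}\label{three}
\eta^{-1}\max_j\|A_j\Delta-s_j\Delta A_j\|_q,\qquad
\eta^2\|\Theta_0\|_q,\qquad\|\Theta_1\|_q
\end{equation}
are at most $\epsilon\|\Delta\|_q$. Then $Q(\Delta)+D^*\Theta_0D+\Theta_1$ is not positive semidefinite.
\end{proposition}
\begin{proof}
Otherwise there is a sequence of counterexamples with $\epsilon\to0$, with $q$ fixed and $\|\Delta\|_q=1$. We suppress the index of the sequence, and $C$ denotes universal constants.

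Let $\mathcal A$ be the $C^*$-algebra of bounded sequences $x$ of operators on $E$ with $\|[x,|\Delta|]\|_q\to0$. For such $x$ we have $\|[x,|\Delta|^q]\|_1\to0$. Hence the limit
\[
\tau(x)=\lim_\omega\Tr(x|\Delta|^q)
\]
along a free ultrafilter is a tracial state. Let $\mathcal N$ be the von Neumann algebra of its GNS representation.

By H\"older's inequality and the quasi-triangle inequality,
\begin{equation}\label{square}
\|[A_j,\Delta^2]\|_{q/2}\le C\epsilon\eta .
\end{equation}
So $A_j\in\mathcal A$ by \eqref{ando}. Let $\gamma\in\mathcal A$ be the sign of $\Delta$, taken to be $1$ on its kernel. The operator
\[
(A_j\gamma-s_j\gamma A_j)|\Delta|=A_j\Delta-s_j\Delta A_j-s_j\gamma[A_j,|\Delta|]
\]
tends to zero in $\|\cdot\|_q$, so $A_j\gamma=s_j\gamma A_j$ in $\mathcal N$.

Next we show that the row $F=D(\eta^2+D^*D)^{-1/2}$ has entries in $\mathcal A$. Let $L=\left(\begin{smallmatrix}0&D\\D^*&0\end{smallmatrix}\right)$ on $E\oplus E^d$, where $\Delta$ acts diagonally. For $r>0$ the operator $W_r=1-2ir(L+ir)^{-1}$ is unitary. By \eqref{square} and the resolvent identity, $\|[W_r,\Delta^2]\|_{q/2}\le C\epsilon\eta/r$. Now \eqref{ando} gives
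\[
\|[(L+ir)^{-1},|\Delta|]\|_q\le C(\epsilon\eta)^{1/2}r^{-3/2}.
\]
The row $F$ is a corner of
\[
L(\eta^2+L^2)^{-1/2}=\frac2\pi\int_0^\infty\Re\big(L+i\sqrt{\eta^2+u^2}\big)^{-1}du .
\]
Integrating the estimate shows that the commutator of this operator with $|\Delta|$ has $q$-norm at most $C\epsilon^{1/2}$, as required.

Put $P=1-F^*F=\eta^2(\eta^2+D^*D)^{-1}$. Then $\|DP\|\le\eta$, so $DP=0$ over $\mathcal N$. For any column $X\in\mathcal A^d$ our assumption gives
\[
0\le\Tr\big(X^*P\,(Q(\Delta)+D^*\Theta_0D+\Theta_1)\,PX\,|\Delta|^{q-1}\big),
\]
where $|\Delta|^0=1$. By H\"older's inequality the last two terms contribute at most $2\epsilon\|X\|^2$. In the first, write $\Delta=\gamma|\Delta|$ and move $|\Delta|$ to the right, with an error tending to zero. We obtain $\tau(X^*PQ(\gamma)PX)\ge0$. Thus $PQ(\gamma)P\ge0$ in $\MM_d(\mathcal N)$.

Let $e\in\MM_d(\mathcal N)$ be the kernel projection of $F$. As $F$ is a single row, $\tau(e)\ge d-1>d/2$. As $Pe=e$, we have $De=0$ and $eQ(\gamma)e\ge0$. This contradicts Lemma \ref{signature}.
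\end{proof}

\subsection{Halving the defect}

\begin{proof}[Proof of Theorem \ref{open}]
Every unitary is a square and every unitary of determinant one is a commutator, so $w(V)=T$ has a solution. We may therefore assume $0<\delta\le\delta_0$ for a small universal $\delta_0$. It suffices to find $V$ within $C\sqrt\delta$ of $U$ which has defect at most $\delta/2$ and satisfies the winding condition. Iterating this step gives a convergent sequence with total displacement $O(\sqrt\delta)$.

We will choose $b\in(0,1)$ small, and then $\delta_0$ small in terms of $b$. Put $\kappa=b\sqrt\delta$, and let $V\in\UU(n)^d$ minimize
\[
\Psi(V)=\Phi_{\delta/4}\big(w(V)T^*-1\big)+\kappa\sum_j\Phi_{\sqrt\delta}(V_j-U_j).
\]
Let $R=w(V)T^*$. Since $\Psi(V)\le\Psi(U)\le6\delta$,
\[
\|R-1\|\le6\delta,\qquad\|V_j-U_j\|\le6\sqrt\delta/b .
\]
Write $R=e^{iY}$ with $Y$ small and self-adjoint. The defect stays below $2$ along a shortest path from $U$ to $V$, so $\Tr Y=0$ if $d=4$. Suppose, for a contradiction, that $\|R-1\|>\delta/2$.

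Apply Lemma \ref{deriv} to $\varphi(W)=\Phi_{\delta/4}(WR-1)$. As $\varphi$ is $1$-Lipschitz, $\|K+iH\|_1\le1$. The derivative of the penalty is bounded by $\kappa\sum_j\|X_j\|$, so the first-order condition gives
\begin{equation}\label{first}
\|H-A_j^*H\|_1\le\kappa .
\end{equation}
By convexity,
\[
\Re\Tr\big((K+iH)(1-R^*)\big)\ge\varphi(1)-\varphi(R^*)\ge\|R-1\|-\delta/4\ge\|Y\|/\pi .
\]
Since $\|1-R^*-iY\|\le\|Y\|^2/2$, it follows that $|\Tr(HY)|\ge\|Y\|/4$. If $d=4$, then $\Tr Y=0$ gives $\|H_0\|_1\ge1/4$. If $d=3$, then $\|H\|_1\ge1/4$, and \eqref{first} with $j=3$ gives $|\Tr H|\le\kappa/2$. In both cases $\|H_0\|_1\ge1/5$, so $\|\Delta\|_1\ge n/10$ by \eqref{compare}.

We turn to the second-order condition. A quadratic form $Z\mapsto\Re\Tr(BZ^2)$ on self-adjoint matrices is represented by an operator of trace norm at most $n\|B\|_1$. The Hessian of $\Phi_\sigma$ is positive, so its restriction to any subspace has trace norm at most $16n/\sigma$. The form $Z\mapsto\varphi''(iZ,iZ)-\Tr(KZ^2)$ is a sum of one form of each kind, with $\|B\|_1\le1$. So is the second derivative of each $\Phi_{\sqrt\delta}(V_j(t)-U_j)$. Therefore the second derivative of $\Psi$ is
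\[
\langle X,(Q(\Delta)+D^*\Theta_0D+\Theta_1)X\rangle\ge0,
\]
with
\[
\|\Theta_0\|_1\le64n/\delta+n,\qquad\|\Theta_1\|_1\le4\kappa(16n/\sqrt\delta+n).
\]
All these operators preserve self-adjointness, so the inequality extends to the complexification $\MM_n^d$.

Take $q=1$ and $\eta=\sqrt{b\delta}$. By \eqref{compare} and \eqref{first}, the numbers \eqref{three} are at most $\sqrt b\,n$, $65bn$ and $68bn$. For small $b$ this contradicts Proposition \ref{key}.
\end{proof}

\subsection{Lamplighter groups}

Our second tool straightens almost commuting translates of projections. The proof combines Krieger's markers \cite{Kri} with Berg's technique \cite{Berg}, which Putnam applied to minimal Cantor systems in \cite{Put2}. Here we must also deal with periodic points.

\begin{theorem}\label{lamp}
For every $m\ge2$ the group $\ZZ_m\wr\ZZ$ is matricially stable.
\end{theorem}
\begin{proof}
An approximate representation amounts to sequences of unitaries $t$ and of projections $p_1,\dots,p_m$ with sum $1$, such that $[t^jp_\alpha t^{-j},p_\beta]\to0$ for all $j,\alpha,\beta$. Fix $N\ge2$. By a diagonal argument, it suffices to make all these commutators vanish by a perturbation of size $\pi/N+o(1)$.

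\emph{Markers.} Let $\sigma$ be the left shift on $X=\{1,\dots,m\}^\ZZ$. Choose a base point in each orbit of period less than $N$. Given $x\in X$, call $j\in\ZZ$ \emph{periodic} if $\sigma^jx$ agrees on $[-N,N]$ with a sequence $y(j)$ of period less than $N$. Two such sequences which agree in $2N$ consecutive places are equal. So $y(j)$ is unique, and $y(j+1)=\sigma y(j)$ if $j+1$ is also periodic. Call a periodic $j$ \emph{aligned} if $y(j)$ is a base point.

List the words of length $2N+1$ which have no period less than $N$. For each in turn, mark the centres of those occurrences which are at distance at least $N$ from all earlier marks. The marks are $N$-separated, and a position at distance at least $N$ from every mark is periodic. In each gap of length greater than $5N$, add a mark at the aligned position nearest to each finite end, among those at distance at least $N$ from that end. It lies at distance less than $2N$ from the end.

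The final marks are $N$-separated, and they cut $\ZZ$ into intervals $[j,j')$. Call an interval \emph{long} if its length exceeds $5N$. A long interval consists of periodic positions, and its finite endpoints are aligned. The marking rule is local and commutes with $\sigma$, so the following sets are clopen:
\begin{itemize}
\item the set $F$ of all $x$ with $0$ marked, and its subsets $F_v$ on which the \emph{type} $x_{[0,N)}$ equals $v$;
\item for a word $u$ of length $h+N$ with $N\le h\le5N$, the set $B_u$ of $x\in F$ with next mark at $h$ and $x_{[0,h+N)}=u$;
\item for $y$ of period less than $N$, the set $C_y$ of all $x$ for which $0$ lies in a long interval and $y(0)=y$.
\end{itemize}
The sets $C_y$ and $\sigma^jB_u$, $0\le j<h$, partition $X$, and $x_0$ is constant on each. The sets $\sigma C_{\sigma^{-1}y}$ and $C_y$ agree outside $F$, and they meet $F$ only if $y$ is a base point. The set $F$ is partitioned into the \emph{entrances} $B_u$ and $C_y\cap F$, and also into the \emph{exits} $\sigma^hB_u$ and $\sigma C_{\sigma^{-1}y}\cap F$. Each entrance and exit has constant type. The entrance and the exit belonging to $y$ both have type $y_{[0,N)}$.

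\emph{Rewiring.} Choose $L$ so that all these sets, and their shifts by at most $N$ steps, depend only on coordinates in $[-L,L]$. Apply Theorem \ref{vf} to the HNN extension of $\ZZ_m^{2L+1}$ given by the partial shift. After a perturbation tending to zero, the projections $t^{-j}p_\alpha t^j$ with $|j|\le L$ commute. Assigning them to the sets $\{x_j=\alpha\}$ defines a projection $[Z]$ for each set $Z$ above, with $t[Z]t^*=[\sigma Z]$. We identify projections with their ranges.

The rank of $[C_y]$ is constant along each periodic orbit, because $\sigma C_{\sigma^{-1}y}=C_y$ at all points but one. Hence the entrance and the exit belonging to a base point have equal rank. For each $v$ it follows that the sets $B_u$ of type $v$ and the sets $\sigma^hB_u$ of type $v$ have the same total rank. Choose an orthonormal basis of each $[B_u]$ and transport it by $t,\dots,t^h$. There is then a unitary $W$, equal to $1$ off $[F]$ and commuting with each $[F_v]$, which maps each periodic exit onto its entrance and maps the basis vectors of the other exits bijectively to those of the other entrances.

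The unitary $Wt$ permutes the subspaces $[C_y]$ and the basis vectors of the $[\sigma^jB_u]$, $0\le j<h$. Each of these lies in some $p_\alpha$. So all conjugates of the $p_\alpha$ by powers of $Wt$ commute.

\emph{Spreading.} Let $V$ be the principal $N$th root of $W$, and put $V_j=t^jVt^{-j}$ for $0\le j<N$. Then $\|V_j-1\|\le\pi/N$, and the $V_j-1$ are supported on the orthogonal projections $[\sigma^jF]$. Each $V_j$ commutes with the projections $[\sigma^jF_v]\le p_{v_j}$, hence with every $p_\alpha$. For $J=\prod_jV_j^{j+1-N}$ we have
\[
J(Wt)J^*=V_0V_1\cdots V_{N-1}t .
\]
This unitary is within $\pi/N$ of $t$, and together with the $p_\alpha$ it defines a representation.
\end{proof}

\section{Classes of groups}

\subsection{Surface groups}

A closed hyperbolic surface group has one of the relators
\begin{equation}\label{relator}
r=\{a_1,b_1\}\cdots\{a_g,b_g\}\quad(g\ge2),\qquad r=c_1^2\cdots c_h^2\quad(h\ge3).
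\end{equation}

\begin{theorem}\label{surface}
There is a universal constant $C$ with the following property. Let $r$ be as in \eqref{relator}, and let $U$ be a tuple in $\UU(n)$ with $\delta=\|r(U)-1\|<2$. In the orientable case assume $\wind r(U)=0$. Then there is a tuple $V$ in $\UU(n)$ with $r(V)=1$ and $\max_j\|V_j-U_j\|\le C\sqrt\delta$. For each $r$ the exponent $1/2$ is optimal.
\end{theorem}
\begin{proof}
After the substitution \eqref{dyck} in the non-orientable case, we have $r=wr'$, where $r'$ involves only the remaining generators. Apply Theorem \ref{open} with $T=r'(U)^{-1}$.

For optimality, keep this presentation and let $\sigma_x,\sigma_y,\sigma_z$ be the Pauli matrices. Define $U^s$ by sending the first two generators to $e^{is\sigma_x}$ and $e^{is\sigma_y}$, the squared generators to $\sigma_x$, and all others to $1$. Then $r(U^s)=1-2is^2\sigma_z+O(s^3)$. The function $f(V)=\Im\Tr(\sigma_zr(V))$ has zero differential at $U^0$, because $\sigma_z$ anticommutes with $\sigma_x$. So $f$ is $O(s)$-Lipschitz within distance $2s$ of $U^0$. As $f(U^s)=-4s^2+O(s^3)$ and $f$ vanishes on representations, $U^s$ is at distance at least $cs$ from every representation, for some $c>0$.
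\end{proof}

\begin{corollary}
The fundamental group of a closed surface other than the sphere is matricially stable if and only if the surface is non-orientable.
\end{corollary}
\begin{proof}
The orientable case is in \cite{ESS} and the Klein bottle is in \cite{ELP1}. The projective plane has finite fundamental group. Theorem \ref{surface} covers the rest.
\end{proof}

The padding argument of Lubotzky and Salomon \cite{LS} now extends their theorem from $\ZZ^2$ to every genus.

\begin{corollary}
Let $g\ge2$. An $n$-dimensional almost representation of the orientable surface group of genus $g$, with small defect $\delta$, is within $O(\delta^{1/4})$ of a corner of a representation of dimension $(1+O(\sqrt\delta))n$. That is, the group is flexibly stable in the operator norm.
\end{corollary}
\begin{proof}
The winding number $k$ satisfies $|k|\le n\delta/4$. Cancel it by adding $|k|$ summands of size $\lceil\delta^{-1/2}\rceil$, in which $a_1,b_1$ are the Voiculescu matrices in the appropriate order and the other generators are $1$. The new defect is $O(\sqrt\delta)$, and Theorem \ref{surface} applies.
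\end{proof}

\subsection{Hyperbolic crystallographic groups}

Let $G$ be a discrete cocompact group of isometries of the hyperbolic plane. The quotient is a compact surface $\Sigma$, with boundary if $G$ contains reflections.

\begin{theorem}\label{NEC}
Suppose that $\Sigma$ is orientable of genus at least $2$ or non-orientable of genus at least $3$. Then $G$ is matricially stable if and only if it contains an orientation-reversing element.
\end{theorem}
\begin{proof}
We use the standard presentation \cite{Mac}. It obtains $G$ from a free product $\mathbb F\star G_0$ by imposing one relation
\[
r\,x_1\cdots x_k\,e_1\cdots e_l=1 .
\]
Here $r$ is as in \eqref{relator} and $\mathbb F$ is free on its letters. The group $G_0$ is the free product of the finite cyclic groups $\langle x_j\rangle$ and of one group for each of the $l$ boundary components. The latter is an HNN extension, with stable letter $e_j$, of a chain of finite dihedral groups, all edge groups having order two. The group $G$ preserves orientation exactly when $\Sigma$ is orientable and $l=0$.

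By Theorem \ref{vf} we may assume that an approximate representation is exact on $G_0$. If $\Sigma$ is non-orientable, Theorem \ref{open} corrects the last relation by moving three generators of $\mathbb F$. If $\Sigma$ is orientable and $l\ge1$, let $R$ be the value of the relator and multiply $e_1$ by the scalar $\exp(-\tr\log R)$, which tends to $1$. This preserves the relations of $G_0$ and makes $\Tr\log R=0$, so Theorem \ref{open} applies again.

In the remaining case send $a_1,b_1$ to the Voiculescu matrices and all other generators to $1$. A nearby representation would be trivial on the torsion elements $x_j$, hence would satisfy $r=1$. The winding number rules this out.
\end{proof}

Three crosscaps cannot be replaced by two. The obstruction is a trace identity for a perturbation of rank one, in the spirit of Helton and Howe \cite{HH}.

\begin{theorem}\label{index}
For $p\ge2$ the group $G_p=\langle a,b\mid(bab^{-1}a)^p\rangle$ is not matricially stable, but it has a matricially stable normal subgroup of index $2p$.
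\end{theorem}
\begin{proof}
The group $G_p$ is the hyperbolic crystallographic group whose quotient is a Klein bottle with one cone point of order $p$. The element $c=bab^{-1}a$ is the rotation at the cone point, and $b$ reverses orientation. The homomorphism $G_p\to\ZZ_{2p}$ with $a\mapsto1$ and $b\mapsto0$ is injective on $\langle c\rangle$. Its kernel is therefore torsion-free, and it contains $b$. So it is the group of a closed non-orientable surface of Euler characteristic $2p(1/p-1)<0$, and is matricially stable by Theorem \ref{surface}.

On $\CC^{2N}$, with basis $v_0,\dots,v_{2N-1}$, let $b$ be the cyclic shift and let
\[
av_j=\exp\big((-1)^j\pi ij/(Np)\big)v_j .
\]
Then $c$ is diagonal. Its entries for $j\ge1$ are $\exp(\pm\pi i/(Np))$, and its entry for $j=0$ tends to $\omega=e^{-2\pi i/p}$. Thus $\|c^p-1\|\to0$.

Suppose there were representations $a',b'$ at distance $o(1)$ from $a,b$. For large $N$ we would have $c'=1+(\omega-1)e$, where $e$ is a projection of rank one at distance $o(1)$ from the projection onto $v_0$. Taking traces in $b'a'b'^{-1}=c'a'^{-1}$ gives
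\[
\Tr a'-\overline{\Tr a'}=(\omega-1)\Tr(ea'^{-1}).
\]
The left side is purely imaginary. The right side tends to $\omega-1$, which is not.
\end{proof}

\subsection{Baumslag--Solitar groups}

For nonzero integers $m,n$ let $\BS(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle$.

\begin{theorem}\label{BS}
The group $\BS(m,n)$ is matricially stable if and only if $m\ne n$ and $\min(|m|,|n|)=1$. It is never weakly $C^*$-stable, and hence never $C^*$-stable.
\end{theorem}

We have $\BS(m,n)\cong\BS(n,m)\cong\BS(-m,-n)$, and the groups $\BS(m,m)$ and $\BS(1,-1)$ are treated in \cite{ESS}. The next three propositions cover all other cases. In the first we cut the circle along non-periodic orbits, much as Putnam \cite{Put1} did for irrational rotations.

\begin{proposition}
If $|k|\ge2$, then $\BS(1,k)$ is matricially stable.
\end{proposition}
\begin{proof}
Let $(a_n,t_n)$ be an approximate representation, with classes $a,t$ in $\prod\MM_{d_n}/\bigoplus\MM_{d_n}$. Let $L_n\to\infty$ and put $b_n=t_n^{-L_n}a_nt_n^{L_n}$. If $L_n$ grows slowly enough, the sequence $b_n^{k^{L_n-j}}$ represents $t^{-j}at^j$ for every $j\ge0$. Replace $a_n$ by $b_n^{k^{L_n}}$. The class of any sequence of spectral projections of $a_n$ now commutes with every $t^{-j}at^j$, $j\ge0$.

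Fix a small $\epsilon>0$. Divide $\TT$ into equal half-open arcs $I_\alpha$ of length at most $\epsilon$, whose endpoints are not roots of unity. The set $Z$ of endpoints is then disjoint from $Z_j=\{z^{k^j}:z\in Z\}$ for every $j\ge1$. Let $p_\alpha$ be the class of $(1_{I_\alpha}(a_n))_n$.

We claim that $p=p_\alpha$ commutes with $p'=t^jp_\beta t^{-j}$ for $j\ge1$. Both commute with $a$. Choose $g\in C(\TT)$ equal to $0$ on $Z$ and to $1$ on $Z_j$, and put $f(z)=1-g(z^{k^j})$. The functions $1_{I_\alpha}f$ and $1_{I_\beta}g$ are continuous, and $t^jat^{-j}=a^{k^j}$. Hence $pf(a)$ and $p'g(a^{k^j})$ lie in $C^*(a)$, and
\[
[p,p']=[pf(a),p']+[p,p'g(a^{k^j})]=0 .
\]

By Theorem \ref{lamp}, $t$ and the $p_\alpha$ lift to unitaries $t_n'$ and partitions of unity $(p'_{n,\alpha})$ whose translates generate commutative algebras $\mathcal C_n$. Let $\theta$ be the automorphism $\Ad t_n'$ of $\mathcal C_n$. Choose $z_\alpha\in I_\alpha$ and put $c_n=\sum_\alpha z_\alpha p'_{n,\alpha}$. For large $n$ we have $\|c_n-a_n\|\le2\epsilon$. Hence $\theta(c_n)=c_n^ke^{ir_n}$, with $r_n\in\mathcal C_n$ self-adjoint and of norm $O(|k|\epsilon)$. As $\theta$ is an isometry, there is a self-adjoint $s_n\in\mathcal C_n$ with
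\[
ks_n-\theta(s_n)=r_n,\qquad\|s_n\|\le\|r_n\|/(|k|-1).
\]
Then $a_n'=c_ne^{is_n}$ satisfies $\theta(a_n')=(a_n')^k$ and $\|a_n'-a_n\|=O(\epsilon)$. A diagonal argument in $\epsilon$ finishes the proof.
\end{proof}

\begin{proposition}
If $|k|\ge2$, then $\BS(1,k)$ is not weakly $C^*$-stable.
\end{proposition}
\begin{proof}
The map $T(x)=kx\bmod1$ sends each interval $J_l=(l/|k|,(l+1)/|k|)$, $0\le l<|k|$, affinely onto $(0,1)$. Let $\lambda$ be Lebesgue measure. Choose a non-atomic invariant probability measure $\nu\ne\lambda$ with $\nu(J_l)=1/|k|$ for all $l$. The Markov measure of any positive, non-constant, doubly stochastic matrix will do. Put $\nu_s=(1-s)\lambda+s\nu$ for $0\le s\le\frac12$.

Let $N$ be a multiple of $|k|$, and define $x_j(s)$ by $\nu_s([0,x_j(s)])=(j-\frac12)/N$ for $1\le j\le N$. Each $x_j(s)$ is continuous in $s$ and stays in one $J_l$. So $h=\diag(x_j)$ and $h'=\diag(Tx_j)$ belong to $C([0,\frac12],\MM_N)$.

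An interval $I$ contains $N\nu_s(I)+O(1)$ of the points $x_j(s)$. By invariance it contains $N\nu_s(I)+O(|k|)$ of the points $Tx_j(s)$. Since $\nu_s\ge\lambda/2$, the ordered eigenvalues of $h(s)$ and $h'(s)$ differ by $O(|k|/N)$. A path of self-adjoint matrices can be approximated by one with simple spectrum, which is continuously diagonalizable. Hence there is a unitary $t\in C([0,\frac12],\MM_N)$ with $\|tht^*-h'\|=O(|k|/N)$. With $a=e^{2\pi ih}$ we get an approximate representation, and $\tr f(a(s))\to\int f(e^{2\pi ix})\,d\nu_s$ for $f\in C(\TT)$.

In a finite-dimensional representation $z\mapsto z^k$ permutes the spectrum of $a$, which therefore consists of roots of unity. So the spectral distribution of $a$ is constant along a continuous path of representations. Weak $C^*$-stability would thus give $\nu_0=\nu_{1/2}$, which is false.
\end{proof}

The first half of the next proof extends the argument of \cite{ESS} for $\BS(2,3)$. The second is related to Davidson's example in \cite{Dav}.

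\begin{proposition}
If $|m|,|n|\ge2$ and $m\ne n$, then $\BS(m,n)$ is not matricially stable.
\end{proposition}
\begin{proof}
\emph{The case $|m|>|n|$.} Let $g=\gcd(m,n)$. In a finite-dimensional unitary representation, let $\Lambda\subset\TT$ be the group generated by the eigenvalues of $a^g$. Then $\Lambda^{m/g}=\Lambda^{n/g}$, so $\Lambda=\Lambda^{m/g}$ by coprimality. As $\Lambda$ is finitely generated and $|m/g|\ge2$, it is finite of order prime to $m/g$. Thus $a^g$ is a power of $a^m$, and $ta^gt^{-1}$ commutes with $a$.

Now let $mn$ divide $N$ and put $a=\Omega_N$. Order the standard basis as $(e_j)$ by increasing argument in $[0,2\pi)$ of the eigenvalues of $a^m$, and likewise as $(f_j)$ for $a^n$. In both lists the $j$th argument is $2\pi j/N+O(1/N)$. We may arrange that $a$ has eigenvalues $1,e^{2\pi i/m}$ on $e_1,e_2$, and $1,e^{2\pi i/n}$ on $f_1,f_2$. Put
\[
te_1=(f_1+f_2)/\sqrt2,\qquad te_2=(f_1-f_2)/\sqrt2,\qquad te_j=f_j\quad(j>2).
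\]
The relation holds up to $O(1/N)$, while
\[
\|[ta^gt^{-1},a]\|\ge\tfrac12|1-e^{2\pi ig/m}|\,|1-e^{2\pi i/n}|>0 .
\]
So these matrices stay away from all representations.

\emph{The case $n=-m$, $m\ge2$.} Choose a diagonal $m$th root $R$ of $\Omega_N^{-m}$ with spectrum in the closed upper semicircle. Then
\[
a=\begin{pmatrix}\Omega_N&0\\0&R\end{pmatrix},\qquad
t=\begin{pmatrix}0&S_N\\1&0\end{pmatrix}
\]
is an approximate representation, and $t^2=S_N\oplus S_N$. Let $f\colon\TT\to\TT$ have degree one and equal $1$ on the upper semicircle. Then $\{f(a),t^2\}=\{f(\Omega_N),S_N\}\oplus1$ tends to $1$. A homotopy from $f$ to the identity shows that its winding number is $1$ for large $N$. The same would hold for representations $a',t'$ at distance $o(1)$.

But $a'$ and $t'^2$ preserve the eigenspaces of $a'^m$. On each of these $f(a')$ has at most $m$ eigenvalues, so its spectrum has a gap of length $2\pi/m$. Holomorphic functional calculus gives a logarithm $ih$ of $f(a')$ there, with $\|[h,t'^2]\|\le C_m\|[f(a'),t'^2]\|$. For large $N$ the path $e^{ish}$, $0\le s\le1$, then shows that $\wind\{f(a'),t'^2\}=0$, a contradiction.
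\end{proof}

\section{Hilbert--Schmidt stability of surface groups}\label{secHS}

We now use Proposition \ref{key} with $q=2$. In this norm the winding number is no longer an obstruction.

\begin{theorem}\label{HSthm}
The fundamental group of every closed surface is Hilbert--Schmidt stable. More precisely, let $r$ be as in \eqref{relator} and let $U$ be a tuple in $\UU(n)$ with $\delta=\|r(U)-1\|_{\HS}$. Then there is a tuple $V$ in $\UU(n)$ with $r(V)=1$ such that $\max_j\|V_j-U_j\|_{\HS}$ is at most $C\delta^{1/2}$ in the non-orientable case and at most $C\delta^{1/4}$ in the orientable case. The constant $C$ is universal.
\end{theorem}
\begin{proof}
The other surface groups are virtually abelian, hence Hilbert--Schmidt stable \cite{HS}. So we prove the estimates.

Fix $T\in\UU(n)$, with $\det T=1$ if $d=4$. Let $\mathcal O$ be the open set of $V\in\UU(n)^d$ for which $R=w(V)T^*$ does not have the eigenvalue $-1$ and, if $d=4$, has winding number zero. On $\mathcal O$ write $R=e^{iY}$ with $\|Y\|<\pi$, and put
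\[
\mathcal E(V)=-\frac2n\log\Big|\det\frac{1+R}2\Big|=\tr\log\big(1+\tan^2(Y/2)\big).
\]
The sublevel sets of $\mathcal E$ in $\mathcal O$ are compact.

\emph{Claim.} If $U\in\mathcal O$ and $\mathcal E(U)=\alpha^2$ with $0<\alpha\le1$, then a solution of $w(V)=T$ lies within $C\sqrt\alpha$ of $U$ in $\|\cdot\|_{\HS}$.

For a small universal $b>0$, let $V\in\mathcal O$ minimize
\[
\mathcal E(V)+b\alpha\sum_j\|V_j-U_j\|_{\HS}^2 .
\]
Then $\|V_j-U_j\|_{\HS}\le\sqrt{\alpha/b}$. By iteration it suffices to show that $\mathcal E(V)\le\alpha^2/4$. Suppose not.

Multiply the functional by $n$, and apply Lemma \ref{deriv} to the function $\varphi(W)=-2\log|\det\frac12(1+WR)|$. Differentiation gives $K=-1$, $H=-\tan(Y/2)$ and
\[
\varphi''(iZ,iZ)-\Tr(KZ^2)=\tfrac12\Tr(Z^2+HZHZ).
\]
Put $m=\|H\|_{\HS}$. Then $m^2\ge\mathcal E(V)$, so $m>\alpha/2$. The first and second derivatives of $\|V_j(t)-U_j\|_2^2$ are bounded by $2\|X_j\|_2\|V_j-U_j\|_2$ and $2\|X_j\|_2^2$. Minimality therefore gives
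\[
\|H-A_j^*H\|_{\HS}\le2b^{1/2}\alpha^{3/2},\qquad
Q(\Delta)+D^*\Theta_0D+\Theta_1\ge0,
\]
where $\Theta_0Z=\frac12(Z+HZH)$ and $\Theta_1=2b\alpha$.

We next bound $H_0$ from below. Let $c=\tr H$. If $d=3$, the first inequality with $j=3$ gives $|c|\le m/2$ for $b\le1/16$. If $d=4$, then $\tr\arctan H=0$. For $c\ne0$ and all real $x$,
\[
|\arctan x-\arctan c|\le8|x-c|\,\frac{\arctan c}c .
\]
This is clear for $|c|\le1$; otherwise treat $x/c\ge1/2$ and $x/c<1/2$ separately. Averaging over the eigenvalues of $H$ gives $|c|\le8\|H_0\|_{\HS}$. In both cases $\|H_0\|_{\HS}\ge m/9$, so $\|\Delta\|_2\ge nm/18$.

Take $q=2$ and $\eta=b^{1/4}(m/(1+m^2))^{1/2}$. Then $\eta\le b^{1/4}$ and $\eta m\ge b^{1/4}\alpha^{3/2}/4$, while $\|\Theta_0\|_2\le n(1+m^2)/2$. By \eqref{compare}, the numbers \eqref{three} are at most $8b^{1/4}nm$, $b^{1/2}nm$ and $8bnm$. For small $b$ this contradicts Proposition \ref{key}, which proves the claim.

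Now write $r=wr'$ as in the proof of Theorem \ref{surface}. Let $r(U)=e^{iY}$ with $\|Y\|\le\pi$, so that $\|Y\|_{\HS}\le\pi\delta/2$. In the orientable case $\Tr Y=2\pi k$ for an integer $k$ with $|k|\le n\delta/4$. In that case we shift $|k|$ eigenvalues by $\mp2\pi$, to get $\Tr Y=0$, $\|Y\|\le3\pi$ and $\|Y\|_{\HS}=O(\sqrt\delta)$.

Apply the claim successively to the targets $T_j=e^{-ijY/6}w(U)$, $j=1,\dots,6$. Each step starts from $R=e^{iY/6}$, where $\mathcal E\le\min(1,\|Y\|_{\HS}^2)$. The total displacement is $O(\|Y\|_{\HS}^{1/2})$, and $T_6=r'(U)^{-1}$.
\end{proof}

\section{Open questions}

\begin{enumerate}
\item Which of the remaining hyperbolic crystallographic groups are matricially stable?

\emph{Theorems \ref{NEC} and \ref{index} show that the answer depends on more than orientation. We do not know it for triangle reflection groups.}

\item Is a non-orientable hyperbolic surface group weakly $C^*$-stable?

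\emph{Our proof needs a minimizer and a finite-dimensional Hessian, so it says nothing about general $C^*$-algebras. The question from \cite{ESS} of whether $C^*$-stable groups are virtually free is also left open.}

\item Can $1/4$ be replaced by $1/2$ in Theorem \ref{HSthm}?

\emph{The loss occurs only when the winding number is removed.}
\end{enumerate}

\end{document}
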